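# The subobjects of Cuntz semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A new axiom is shown to hold in the Cuntz semigroup of every C\*-algebra, and to characterize the objects of the category $\mathbf{Cu}$ that embed in a Cuntz semigroup. The C\*-algebra can always be taken to have real rank zero.

**1.** Coward, Elliott and Ivanescu proved in [8] that the Cuntz semigroup $\mathrm{Cu}(A)$ of a C\*-algebra lies in a certain category $\mathbf{Cu}$, and that the resulting functor is continuous. The objects of $\mathbf{Cu}$ are the ordered abelian monoids with least element $0$ in which increasing sequences have suprema, every element is the supremum of a rapidly increasing sequence $x_1\ll x_2\ll\cdots$, and suprema and $\ll$ are compatible with addition. Here $x\ll y$ means that every increasing sequence with supremum at least $y$ has a term at least $x$. Morphisms preserve all of this structure, and an *embedding* is a morphism that also reflects the order. An object is *countably based* if the rapidly increasing sequences can all be chosen from one countable set.

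The category has since been cut down by the axioms (O5) of [15] and [2], (O6) of [13], (O7) of [1], and (O8) of [16], which are recalled in the Appendix. These are necessary conditions only, and the survey [9] reports that a description of the range of the invariant is far out of reach. We shall describe the range up to embedding. This requires an axiom that does not follow from the four just mentioned.

Let $S$ be an object of $\mathbf{Cu}$. A *list* is a finite multiset $w$ of non-zero elements of $S$, and $|w|\in S$ is its sum. A *descent* is a pair $(v,u)$ of lists with $v$ non-empty and $|u|\ll|v|$. To *perform* this descent on a list containing $v$ is to replace $v$ by $u$. To *undo* it on a list containing $u$ is to replace $u$ by $v$. A *run* is a finite sequence of lists, each obtained from the preceding one by performing or undoing a descent, such that at no moment has any descent been undone more often than it has been performed. The axiom is:

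**(R)** *For every run $w_0,w_1,\dots,w_n$, one has $|w_n|\le |w_0|$.*

Among projections, a descent leaves behind a complement, which may be put back later. Axiom (R) says that one may calculate in the same way with arbitrary elements, although these have only approximate complements.

The theorem below sharpens Theorem 1 of [8] and supplies its converse. It shows that (R) defines the smallest full subcategory of $\mathbf{Cu}$ that contains all Cuntz semigroups and contains every object embedding in one of its members. As this subcategory is full, the continuity theorem of [8] holds in it unchanged.

We do not determine the range up to isomorphism. For instance, $\{0,1,\infty\}$, with $1+1=\infty$, satisfies (R) but is not a Cuntz semigroup: the class $1$ would be that of a minimal projection, whose multiples are distinct.

**Theorem.** *For an object $S$ of $\mathbf{Cu}$, the following are equivalent.*

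*(i) $S$ satisfies* (R).

*(ii) $S$ embeds in $\mathrm{Cu}(A)$ for some C\*-algebra $A$.*

*(iii) $S$ embeds in $\mathrm{Cu}(A)$ for some unital C\*-algebra $A$ of real rank zero.*

*If $S$ is countably based, $A$ may be chosen separable. The conditions hold whenever $S$ is weakly cancellative, i.e., whenever $x+z\ll y+z$ implies $x\ll y$. They do not follow from* (O5)–(O8).

*Proof.* We use Theorems 2 and 3 below, whose proofs are independent of this one. We write $V(A)$ for the monoid of Murray–von Neumann classes of projections in matrix algebras over $A$. Recall that Cuntz subequivalence and Murray–von Neumann subequivalence agree for projections.

That (ii) implies (iii), with separability preserved, is Theorem 2 applied to the unitization.

Assume (iii). An embedding takes runs to runs and reflects the order, so we may suppose that $S=\mathrm{Cu}(A)$, with $A$ of real rank zero. Each $s\in S$ is then the supremum of an increasing sequence of classes of projections $e_{s,k}$. (See the proof of Corollary 5 of [8]; this implication does not use stable rank one.) For a list $w$, let $e_k(w)\in V(A)$ be the sum of the classes $[e_{s,k}]$, $s\in w$.

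Fix a run $w_0,\dots,w_n$, and take $k$ so large that $|u|\le e_k(v)$ in $S$ for each of the finitely many descents $\rho=(v,u)$ that occur. Then
$$e_k(v)=e_k(u)+c_\rho\quad\text{for some }c_\rho\in V(A).$$
Add to $e_k(w_i)$ one copy of $c_\rho$ for each performance of a descent $\rho$ that has not been undone by time $i$. The result does not depend on $i$. Hence $e_k(w_n)\le e_k(w_0)\le|w_0|$ in $S$. Letting $k\to\infty$ proves (i).

Assume (i). Let $S_0\subseteq S$ be a submonoid from which all the rapidly increasing sequences can be chosen, and take it countable if $S$ is countably based. Let $I$ be the disjoint union of $S_0\setminus\{0\}$ and the set of descents with entries in $S_0$. Let $A_0$ be $c_0(I)$ with a unit adjoined, and denote the minimal projections of $c_0(I)$ by $e_i$, $i\in I$. Put $e_0=0$, and for a list $w$ in $S_0$ put $e(w)=\bigoplus_{s\in w}e_s$.

Let $A$ be obtained from $A_0$, as in Section 3, by adjoining for each descent $\rho=(v,u)\in I$ a universal equivalence between $e(v)$ and $e(u)\oplus e_\rho$. If $S_0$ is countable, $A$ is separable. For lists in $S_0$ we have, over $A$,
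$$|w'|\ll|w|\ \Longrightarrow\ e(w')\precsim e(w)\ \Longrightarrow\ |w'|\le|w|. \tag{1}$$
The first implication holds by construction. For the second, Theorem 3 gives $y\in V(A_0)$ and a finite sequence of substitutions
$$[e(v)]\longleftrightarrow[e(u)]+[e_\rho]$$
leading, in $V(A_0)$, from $[e(w)]$ to $[e(w')]+y$. Substitutions preserve the rank at infinity, so all the terms lie in the free abelian monoid on $I$. A substitution from right to left consumes a copy of $[e_\rho]$, which only an earlier substitution from left to right can have produced. Deleting all the $[e_\rho]$ therefore leaves a run from $w$ to a list containing $w'$, and (R) gives $|w'|\le|w|$.

Now define
$$\alpha(s)=\sup\{[e_t]:\ t\in S_0,\ t\ll s\}\in\mathrm{Cu}(A).$$
If $(s_n)$ is rapidly increasing in $S_0$ with supremum $s$, then by (1) the sequence $([e_{s_n}])$ is increasing and cofinal in this set. So the supremum exists. Clearly $\alpha$ preserves zero and the order. It preserves suprema, because $t\ll\sup_k x_k$ implies $t\ll x_k$ for some $k$. If $s'\ll s$, then $s'\ll s_n$ for some $n$, whence
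$$\alpha(s')\le[e_{s_n}]\ll[e_{s_n}]\le\alpha(s).$$
If $(t_n)$ is a corresponding sequence for $t$, then (1) gives
$$[e_{s_n+t_n}]\le[e_{s_{n+1}}]+[e_{t_{n+1}}]\le[e_{s_{n+2}+t_{n+2}}],$$
so $\alpha$ is additive. Finally, if $\alpha(s)\le\alpha(t)$, then each $[e_{s_n}]$ is below some $[e_{t_m}]$. By (1), $s_n\le t_m\le t$, and so $s\le t$. This proves (ii).

Suppose that $S$ is weakly cancellative, and consider a run. Let $z$ and $z'$ be the sums of the $|v|$ and of the $|u|$, respectively, over the descents performed and not undone, counted with multiplicity. Then $|w_n|+z=|w_0|+z'$ and $z'\ll z$. For $x\ll|w_n|$ we obtain $x+z'\ll|w_0|+z'$, and hence $x\ll|w_0|$. Thus (R) holds.

The last assertion is proved in the Appendix. ∎

**2.** Wehrung showed that every conical monoid order-embeds in a refinement monoid [20]. We need a counterpart for C\*-algebras: enough projections can be adjoined to reach real rank zero without creating any new comparison between the original elements.

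Write $x>y$ if $x-y$ is positive and invertible. Call a unital inclusion $A\subseteq B$ *conservative* if, for all matrices $a,b,s,t$ over $A$ of compatible sizes, with $s$ and $t$ self-adjoint, the inequality
$$(a+yb)^*\,t\,(a+yb)>s \tag{2}$$
has a solution $y$ over $A$ whenever it has one over $B$.

Our method is to linearize a polynomial, apply the Hahn–Banach theorem, and then use the order in which the multiplications were carried out. The first two steps are familiar from non-commutative Positivstellensätze such as [10]. Convexity of the state space was recently used by Ravnanger, Rørdam and Toyota [12] to obtain a different non-stable obstruction. Their work suggested looking in this direction, though none of its results is needed here.

Two elementary facts will be used both here and in Section 3.

(A) *Let $T$ be a self-adjoint element of a unital C\*-algebra, and $W$ a real linear space of self-adjoint elements. If $\varphi(T)>0$ for every state $\varphi$ vanishing on $W$, then $T+w>0$ for some $w\in W$.*

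Indeed, otherwise a functional separating $T+W$ from the open cone of positive invertible elements is, after normalization, a state vanishing on $W$ with $\varphi(T)\le0$.

(B) *A complex square matrix $\Lambda$ whose lower right principal minors are non-zero factors as $UDL$, where $U$ and $L$ are upper and lower triangular with ones on the diagonal, and $D$ is diagonal and invertible. If $\Lambda$ is self-adjoint, then $U=L^*$ and $D$ is real.*

This is Gaussian elimination. The hypothesis can always be arranged by adding an arbitrarily small real multiple of the identity.

**Theorem.** *Every unital C\*-algebra $A$ is contained conservatively in a C\*-algebra $B$ of real rank zero. In particular, $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ is an embedding, and the stable ranks satisfy $\mathrm{sr}(A)\le\mathrm{sr}(B)$. If $A$ is separable, $B$ may be chosen separable. If $A$ is separable and simple, $B$ may be chosen separable and simple.*

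*Proof.* We begin with the two consequences. For positive $s,t\in M_n(A)$, the relation $s\precsim t$ holds exactly when $y^*ty>s-\varepsilon$ is solvable for every $\varepsilon>0$. A conservative inclusion therefore reflects Cuntz comparison of matrices. Every element of $\mathrm{Cu}(A)$ is the supremum of a rapidly increasing sequence of classes of matrices, so the morphism $\mathrm{Cu}(A)\to\mathrm{Cu}(B)$ reflects the order.

By [11], $\mathrm{sr}(A)\le n$ if and only if, whenever $a\in M_{n,1}(A)$ and $b\in A$ satisfy $a^*a+b^*b>0$, there is $y\in M_{n,1}(A)$ with $(a+yb)^*(a+yb)>0$. This is an instance of (2), so $\mathrm{sr}(A)\le\mathrm{sr}(B)$.

For self-adjoint $h\in A$, let $B_h$ be the universal unital C\*-algebra generated by a unital copy of $A$ and a projection $p$ with
$$ph_+=h_+,\qquad ph_-=0.$$
Every representation of $A$ extends to $B_h$, by taking for $p$ the spectral projection of $h$ for $(0,\infty)$. Hence $A\subseteq B_h$. The projection $p$ commutes with $h$, and $h+\gamma(2p-1)$ is invertible for every $\gamma>0$. Thus $h$ is a limit of invertible self-adjoint elements of $B_h$.

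*First step: the inclusion $A\subseteq B_h$ is conservative.*

Suppose that $y$ solves (2) over $B_h$, where $s\in M_n(A)$. We may assume that the entries of $y$ are sums of monomials in $p$ and elements of $A$. To compute $(a+yb)\xi$ for a vector $\xi$, evaluate these monomials from the right. Let $\zeta_j$ be the $j$th vector to which $p$ is applied, and $\eta_j$ the result. This gives expressions
$$\zeta_j=a_jb\xi+\sum_{i<j}a_{ji}\eta_i\quad(1\le j\le m),\qquad c=a\xi+c_0b\xi+\sum_jc_j\eta_j, \tag{3}$$
with coefficients over $A$, such that $c=(a+yb)\xi$ whenever $\eta_j=p\zeta_j$ for all $j$.

Now regard $\xi,\eta_1,\dots,\eta_m$ as independent variables, that is, as the coordinate maps on $A^N$, where $N=n+m$. Put $\theta_j=\zeta_j-\eta_j$. Then $\xi,\eta_j,\zeta_j,\theta_j$ and $c$ are matrices over $A$ with $N$ columns. Let $\eta,\zeta,\theta$ be the matrices with rows $\eta_j,\zeta_j,\theta_j$. In $M_N(A)$ set
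$$T=c^*tc-\xi^*s\xi,\qquad d=\sum_j\big(\eta_j^*h_-\eta_j+\theta_j^*h_+\theta_j\big),$$
$$W=\{\kappa d+\operatorname{Re}(\eta^*\Lambda\theta):\ \kappa\in\mathbb R,\ \Lambda\in M_m(\mathbb C)\}.$$

Let $\varphi$ be a state of $M_N(A)$ vanishing on $W$. It is given by a unit vector $\Xi\in H^N$, where $H$ carries a representation of $A$. For all $i$ and $j$,
$$h_-\eta_j\Xi=0,\qquad h_+\theta_j\Xi=0,\qquad \eta_i\Xi\perp\theta_j\Xi.$$
Let $p$ act on $H$ as the projection onto the closed span of $h_+H$ and the vectors $\eta_j\Xi$. This subspace is orthogonal to $h_-H$ and to every $\theta_j\Xi$. So we obtain a representation of $B_h$ in which $\eta_j\Xi=p\zeta_j\Xi$ for all $j$. By (3), $\xi\Xi\neq0$, since otherwise $\Xi=0$. Also $c\,\Xi=(a+yb)\xi\Xi$. Hence $\varphi(T)>0$ by (2).

By (A), there are $\kappa$, $\Lambda$ and $\delta>0$ such that
$$T+\kappa d+\operatorname{Re}(\eta^*\Lambda\theta)\ge\delta. \tag{4}$$
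After a small perturbation, and with a smaller $\delta$, we may write $\Lambda=UDL$ as in (B). Choose an invertible diagonal matrix $D'$, with no negative real entry, such that $DD'$ is purely imaginary. (Take $D'_{jj}=\pm i\overline{D_{jj}}$, with a suitable sign.) The matrix $K=L^{-1}D'U^*$ is lower triangular with diagonal $D'$, and $\Lambda K=UDD'U^*$ is skew-adjoint. For $0\le\tau\le1$ define
$$M(\tau)=\big(\tau+(1-\tau)K\big)^{-1},\qquad F(\tau)=\tau M(\tau).$$
Then $F$ is a continuous path of lower triangular matrices from $0$ to $1$. Since $1-F=(1-\tau)KM$,
$$\operatorname{Re}\big(F^*\Lambda(1-F)\big)=\tau(1-\tau)\,M^*\operatorname{Re}(\Lambda K)\,M=0. \tag{5}$$

For $\gamma>0$, choose a continuous function $\tau_\gamma:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-\gamma]$ and to $1$ on $[\gamma,\infty)$. Put $F_\gamma=(F\circ\tau_\gamma)(h)\in M_m(A)$. Because $F_\gamma$ is lower triangular and $\zeta_j$ involves only $\xi,\eta_1,\dots,\eta_{j-1}$, the equations
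$$\xi X=1_n,\qquad \eta X=F_\gamma\,\zeta X$$
determine a matrix $X\in M_{N,n}(A)$ recursively. Its norm is bounded independently of $\gamma$, and $X^*X\ge1$. By (3), each $\eta_jX$ is a left multiple of $b$. Hence $cX=a+y'b$ for some $y'$ over $A$.

We have $\theta X=(1-F_\gamma)\zeta X$, so (5) gives $X^*\operatorname{Re}(\eta^*\Lambda\theta)X=0$. Moreover $\|X^*dX\|=O(\gamma)$, since $F\circ\tau_\gamma$ vanishes on $(-\infty,-\gamma]$ and equals $1$ on $[\gamma,\infty)$. Multiplying (4) by $X^*$ and $X$, we find
$$(a+y'b)^*t(a+y'b)-s\ \ge\ \delta-O(\gamma).$$
For small $\gamma$, then, $y'$ solves (2).

*Second step: if $A$ is separable, simple and infinite-dimensional, then $B_h$ is simple for a dense set of $h$.*

Let $C$ be the full unital free product of $A$ and $\mathbb C^2=C^*(1,p)$. For $x\in C$, let $x_h$ be its image in $B_h$. If $h_n\to h$, then the map $C\to\prod B_{h_n}/\bigoplus B_{h_n}$ factors through $B_h$. Therefore $h\mapsto\|x_h\|$ is upper semicontinuous. It follows that for positive $x\in C$ the set
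$$O_x=\{h:\ \|x_h\|<1\}\cup\{h:\ x_h\text{ is full in }B_h\}$$
is open. (Fullness means that $\|(1-\sum_i z_ixz_i')_h\|<1$ for some $z_i,z_i'\in C$.)

To see that $O_x$ is dense, suppose that $\|x_h\|\ge1$, and let $\gamma>0$. Choose a faithful unital representation of $B_h$ on a separable Hilbert space $H$, and view it as a representation $\rho$ of $C$. Every unital representation of $A$ is faithful and contains no non-zero compact operator in its image. By Voiculescu's theorem [19], any two such representations on separable spaces are approximately unitarily equivalent. So there are irreducible representations $\pi_n$ of $A$ on $H$ converging to $\rho|_A$ pointwise in norm. By Kaplansky's density theorem, there are self-adjoint contractions $k_n\in A$ with $\pi_n(k_n)\to\rho(2p-1)$ strongly. Put $h_n=h+\gamma k_n$.

Choose continuous functions $f,g:\mathbb R\to[0,1]$ such that $f=0$ on $(-\infty,0]$ and $f=1$ on $[\gamma,\infty)$, while $g=0$ on $(-\infty,-\gamma]$ and $g=1$ on $[0,\infty)$. Since $\pi_n(h_n)\to\rho(h+\gamma(2p-1))$ strongly, both $\pi_n(f(h_n))$ and $\pi_n(g(h_n))$ converge strongly to $\rho(p)$. In $B_{h_n}$ we have $f(h_n)\le p\le g(h_n)$.

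Suppose that none of the elements $x_{h_n}$ is full. The quotient of $B_{h_n}$ by the ideal generated by $x_{h_n}$ then contains $A$, as $A$ is simple. So $\pi_n$ extends to a representation of this quotient on a Hilbert space containing $H$. View the extension as a representation $\sigma_n$ of $C$, with $\sigma_n(x)=0$. For $\omega\in H$,
$$\|\sigma_n(p-f(h_n))\omega\|^2\le\langle\pi_n((g-f)(h_n))\omega,\omega\rangle\to0,$$
and hence $\|\sigma_n(p)\omega-\rho(p)\omega\|\to0$. The elements $z\in C$ for which $\|\sigma_n(z)\omega-\rho(z)\omega\|\to0$ for all $\omega\in H$ form a closed subalgebra. It contains $A$ and $p$, so it is $C$. Thus $\rho(x)=0$, a contradiction. Some $h_n$ therefore lies in $O_x$, and $\|h_n-h\|\le\gamma$.

Let $z$ run through a countable dense set of positive elements of $C$. By Baire's theorem, the intersection of the sets $O_{(z-1)_+}$ is dense. Let $h$ belong to it, and let $J$ be a non-zero closed ideal of $B_h$. Some $z_h$ is at distance less than $1$ from a positive element of $J$ of norm $3$. Then $(z_h-1)_+$ lies in $J$ and has norm greater than $1$, so it is full. Hence $B_h$ is simple.

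*Third step: iteration.*

Conservative inclusions are closed under composition. Since (2) is an open condition on $y$, the closure of an increasing union of conservative extensions of $A$ is also one. Apply the first step successively, transfinitely if necessary, to a dense set of self-adjoint elements of $A$. This yields a conservative extension $A_1$ in which every self-adjoint element of $A$ is a limit of invertible self-adjoint elements. Repeat to obtain $A\subseteq A_1\subseteq A_2\subseteq\cdots$. The inductive limit $B$ has real rank zero.

If $A$ is separable, countably many applications suffice at each stage, and $B$ is separable. If $A$ is also simple, we may assume that it is infinite-dimensional. At the $j$th application in each stage, replace the element $h$ by one within $1/j$ of it as in the second step, having listed each element of the dense set infinitely often. All the algebras are then simple, and so is $B$. ∎

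**3.** Bergman proved in [6] that adjoining to an algebra over a field a universal isomorphism between two non-zero finitely generated projective modules imposes exactly that one relation on the monoid of such modules. We need a version of this for C\*-algebras.

Let $A$ be a unital C\*-algebra, and let $(p_r,q_r)$ be a family of pairs of non-zero projections in matrix algebras over $A$. Let $B$ be the universal unital C\*-algebra generated by a unital copy of $A$ and the entries of matrices $v_r$ with
$$v_r^*v_r=p_r,\qquad v_rv_r^*=q_r.$$
In a faithful representation of $A$ of sufficiently large multiplicity, the ranges of all the $p_r$ and $q_r$ have the same infinite dimension. Hence $A\subseteq B$. Let $\equiv$ be the congruence on $V(A)$ generated by the relations $[p_r]\equiv[q_r]$.

**Theorem.** *The natural map $V(A)/{\equiv}\to V(B)$ is injective. If $x$ and $x+y$ belong to its image, then so does $y$. If $K_0(A)\to K_0(B)$ is surjective, then the map is an isomorphism.*

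*Proof.* We identify projections with the finitely generated projective modules they define. Let $e\ne0$ and $f$ be projections over $A$, and let $z:e\to f$ be a left invertible matrix over $B$. Its cokernel is represented by the projection $f-z(z^*z)^{-1}z^*$, so the class of the cokernel is locally constant in $z$. We shall prove:

> The cokernel of $z$ is equivalent to a projection $g$ over $A$, and if $g=0$ then $[e]\equiv[f]$.

Applied to an isometry $z$, this gives the second assertion. Applied to a unitary $z$, it gives the first. (The case $e=0$ of both is trivial.) For the third, let $y\in V(B)$. Surjectivity on $K_0$ gives $y+x+x_0=x'+x_0$, with $x$ and $x'$ in the image. We may enlarge $x_0$ to the class of a free module, and the second assertion then applies.

We may assume that the entries of $z$ are polynomials in elements of $A$ and entries of the $v_r$ and $v_r^*$. Linearize as in Section 2. We obtain matrices $w_1,\dots,w_m$, each $w_j$ being $v_{r(j)}$ or $v_{r(j)}^*$, with source and range projections $s_j$ and $t_j$. On
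$$E=e\oplus t_1\oplus\cdots\oplus t_m,$$
with coordinates $\xi,\eta_1,\dots,\eta_m$, we also obtain matrices $\zeta_j:E\to s_j$ and $c:E\to f$ over $A$. Here $\zeta_j$ involves only $\xi,\eta_1,\dots,\eta_{j-1}$, and the equations $\eta_j=w_j\zeta_j$ imply $c=z\xi$.

Put $(x_j,y_j)=(\zeta_j,\eta_j)$ if $w_j=v_{r(j)}$, and $(x_j,y_j)=(\eta_j,\zeta_j)$ otherwise. The $j$th equation then reads $y_j=v_{r(j)}x_j$.

Let $\varphi$ be a state of the endomorphism algebra of $E$ over $A$ that vanishes on $x_i^*x_j-y_i^*y_j$ whenever $r(i)=r(j)$. It is given by a unit vector $\Xi$ in a representation of $A$. After adding a summand to this representation, we may suppose that the ranges of all the $p_r$ and $q_r$ have the same infinite dimension. For each $r$, the assignment $x_j\Xi\mapsto y_j\Xi$, for $r(j)=r$, preserves inner products. It therefore extends to a unitary from the range of $p_r$ onto that of $q_r$. This gives a representation of $B$ in which $\eta_j\Xi=w_j\zeta_j\Xi$ for all $j$. Hence $\xi\Xi\ne0$ and $c\,\Xi=z\xi\Xi\ne0$.

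By (A), there is a self-adjoint scalar matrix $\Lambda=(\lambda_{ij})$, with $\lambda_{ij}=0$ unless $r(i)=r(j)$, such that
$$c^*c+\sum_{i,j}\lambda_{ij}(x_i^*x_j-y_i^*y_j)>0.$$
Perturb $\Lambda$ and apply (B) to each block $\{j:r(j)=r\}$. We get $\Lambda=L^*DL$, where $L$ has the same block pattern as $\Lambda$.

Replace $x_j$ by $\sum_{i\le j}L_{ji}x_i$ and $y_j$ by $\sum_{i\le j}L_{ji}y_i$. This alters $\zeta_j$ and $\eta_j$ only by terms in $\xi,\eta_1,\dots,\eta_{j-1}$. The new $\eta_j$ thus arise from an invertible triangular change of coordinates over $A$, and the new equations $\eta_j=w_j\zeta_j$ are equivalent to the old ones. We may therefore assume that, for some non-zero real numbers $d_j$,
$$c^*c+\sum_jd_j(\zeta_j^*\zeta_j-\eta_j^*\eta_j)>0. \tag{6}$$

For $0\le\tau\le1$ let $G_\tau$ be the matrix over $B$ with block rows $c,u_1(\tau),\dots,u_m(\tau)$, where
$$u_j(\tau)=\begin{cases}\zeta_j-\tau w_j^*\eta_j:\ E\to s_j&\text{if }d_j>0,\\[2pt] \eta_j-\tau w_j\zeta_j:\ E\to t_j&\text{if }d_j<0.\end{cases}$$
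Each $G_\tau$ is left invertible. Otherwise it would annihilate a unit vector $\Xi$ in some representation of $B$. We would then have $c\,\Xi=0$ and $d_j(\|\zeta_j\Xi\|^2-\|\eta_j\Xi\|^2)\le0$ for every $j$, contrary to (6). Hence $G_0$ and $G_1$ have isomorphic cokernels.

Over $B$, take $\xi$ and the differences $\eta_j-w_j\zeta_j$ as coordinates on $E$. Row operations then reduce $G_1$ to the direct sum of $z$ and an isomorphism, so $G_1$ has the same cokernel as $z$. On the other hand, $G_0$ is a matrix over $A$, and it is left invertible over $A$ by spectral permanence. Its cokernel is the required $g$.

Suppose now that $g=0$, so that $G_0$ is an isomorphism over $A$. Write $u_j=u_j(0)$, which involves only $\xi,\eta_1,\dots,\eta_j$. Let $N_j$ be the common kernel of $u_1,\dots,u_j$ in the $A$-module $e\oplus t_1\oplus\cdots\oplus t_j$, so that $N_0=e$. Then $N_j$ is the kernel of $u_j$ on $N_{j-1}\oplus t_j$. This restriction of $u_j$ is surjective, because $G_0$ is.

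If $d_j<0$, then $u_j=\eta_j$ and $N_j=N_{j-1}$. If $d_j>0$, then $u_j=\zeta_j$ does not involve $\eta_j$, so it maps $N_{j-1}$ onto $s_j$. With $P$ its kernel there,
$$N_{j-1}\cong P\oplus s_j,\qquad N_j=P\oplus t_j.$$
By induction, each $N_j$ is finitely generated and projective, and $[N_{j-1}]\equiv[N_j]$. Finally, $c$ maps $N_m$ isomorphically onto $f$. Hence $[e]\equiv[f]$. ∎

**4.** Theorem 2 carries the known failures of comparison in simple C\*-algebras over to real rank zero. This answers in the negative three questions discussed as open in Section 1.3 of [3]. They ask whether simple C\*-algebras of real rank zero satisfy the dichotomy between stable finiteness and pure infiniteness, whether they have strict comparison, and whether C\*-algebras of real rank zero are separative. (The last question goes back to [5]. Separativity means that $2x=x+y=2y$ implies $x=y$ in $V(A)$.) We make no claim that our algebras are nuclear or exact, so the nuclear versions of these questions are not settled here.

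**Corollary.** *There are simple, separable, unital C\*-algebras of real rank zero with each of the following properties.*

*(a) The algebra contains an infinite projection and a non-zero finite projection.*

*(b) The algebra is stably finite, and its Cuntz semigroup is not almost unperforated; thus strict comparison fails.*

*(c) The algebra is stably finite, has stable rank at least any prescribed integer $n\ge2$, and is not separative.*

*Proof.* Apply Theorem 2 to a simple, separable, unital algebra $A$, and let $B$ be the simple extension obtained. In a simple C\*-algebra, a non-zero projection $e$ is infinite exactly when $2[e]\le[e]$. Hence finite projections over $A$ remain finite over $B$. In particular, $B$ is stably finite if $A$ is.

For (a), let $A$ be Rørdam's simple separable unital algebra with both a finite and an infinite projection [14]. For (b), let $A$ be Toms's simple unital AH algebra whose Cuntz semigroup is not almost unperforated [17]. The failure persists under an embedding.

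For (c), let $A$ be Villadsen's simple unital AH algebra of stable rank $n$ [18]. Then $\mathrm{sr}(B)\ge n$. Real rank zero together with cancellation implies stable rank one (6.5.2 of [7]), so there are $x\ne y$ and $z$ in $V(B)$ with $x+z=y+z$. By stable finiteness, $x$ and $y$ are non-zero. By simplicity, $z$ is below a multiple of each. In a separative monoid this would force $x=y$ (Lemma 2.1 of [5]). ∎

**5.** For projections, the range problem can be solved up to isomorphism. Recall from [4] that a finitely separated graph $(E,C)$ is a directed graph together with, for each vertex $w$, a partition $C_w$ of the edges leaving $w$ into finite non-empty sets. The monoid $M(E,C)$ is generated by the vertices, subject to the relations
$$w=\sum_{e\in X}r(e)\qquad(X\in C_w),$$
where $r(e)$ is the terminal vertex of $e$. The C\*-algebra $C^*(E,C)$ is universal for orthogonal vertex projections and elements $e$ such that each row $v_X=(e)_{e\in X}$ satisfies $v_X^*v_X=\bigoplus_{e\in X}r(e)$ and $v_Xv_X^*=w$.

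The first statement below answers Problem 7.6 of Ara and Goodearl [4], repeated as Problem 8.4.1 of [3]. A monoid is *conical* if $x+y=0$ implies $x=y=0$.

**Corollary.** *For every finitely separated graph, the natural map $M(E,C)\to V(C^*(E,C))$ is an isomorphism. Consequently, an abelian monoid is isomorphic to $V(A)$ for some C\*-algebra $A$ if and only if it is conical.*

*Proof.* Adjoining a unit to $C^*(E,C)$ gives the algebra $B$ of Section 3, formed from $A=c_0(E^0)+\mathbb C1$ and the matrices $v_X$. By Theorem 5.2 of [4], the vertex projections generate $K_0(C^*(E,C))$. Thus $K_0(A)\to K_0(B)$ is surjective, and Theorem 3 gives $V(B)\cong V(A)/{\equiv}$. The classes of rank zero in the quotient $\mathbb C$ form $V(C^*(E,C))$ on the left and $M(E,C)$ on the right.

The monoid $V(A)$ is always conical. Conversely, given a conical monoid $M$, take its non-zero elements as vertices. For each pair $x,y$ of them, put into $C_{x+y}$ a set of two edges, ending at $x$ and at $y$. Then $M(E,C)\cong M$. ∎

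**6. Appendix.** We construct a countably based object of $\mathbf{Cu}$ that fails (R) and satisfies the following four axioms.

(O5) If $x+y\le z$, $x'\ll x$ and $y'\ll y$, then there is $c$ with $x'+c\le z\le x+c$ and $y'\ll c$.

(O6) If $x'\ll x\le y+z$, then there are $e\le x,y$ and $f\le x,z$ with $x'\le e+f$.

(O7) If $x_i'\ll x_i\le w$ for $i=1,2$, then there is $x$ with $x_1',x_2'\ll x\le w$ and $x\le x_1+x_2$.

(O8) If $2w=w$, $x+y\ll z+w$, $x'\ll x$ and $y'\ll y$, then there are $z_1,z_2$ with $z_1+z_2\ll z$, $x'\ll z_1+w$, $y'\ll z_2+w$, $z_1\ll x+w$ and $z_2\ll y+w$.

Let $Q$ be the set of the seven non-identity elements of $(\mathbb Z/2)^3$, written multiplicatively. Put $a\circ a=a$, and $a\circ b=ab$ for $a\ne b$. The relation $a\circ b=c$ is symmetric in $a,b,c$.

Define a monoid $V$, graded by a rank, as follows. In rank zero it has only $0$. In rank one it has the elements $a\in Q$, and in rank two it has symbols $\bar a$, $a\in Q$. In rank three it has two elements $3_+$ and $3_-$, and in each higher rank it has one element. The only sums to be specified are
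$$a+b=\overline{a\circ b},\qquad \bar a+b=b+\bar a=\begin{cases}3_+&\text{if }a=b,\\ 3_-&\text{if }a\ne b.\end{cases}$$
Associativity follows from the symmetry just noted. By inspection, every element of $V$ is a summand of every element of greater rank.

Let $S=V\sqcup(0,\infty]$. Call the elements of $(0,\infty]$ *soft*, each being its own rank. A sum involving a soft element is the soft element of the total rank. Declare $x\le y$ if $x=y$, or $\operatorname{rk}x<\operatorname{rk}y$, or $x$ is soft and $\operatorname{rk}x=\operatorname{rk}y$.

This order is compatible with addition. An increasing sequence is either eventually constant or has as supremum the soft element of the limiting rank. Hence $x\ll y$ exactly when $\operatorname{rk}x<\operatorname{rk}y$ or $x\le y\in V$. It follows that $S$ is a countably based object of $\mathbf{Cu}$.

For (O5), take $c=\infty$ if $z=\infty$, and $c=y$ if $x+y=z$. Suppose that neither holds. If $x$ is soft, choose $t$ with $\operatorname{rk}x'<t<\operatorname{rk}x$, and take $c$ soft of rank $\operatorname{rk}z-t$. If $x\in V$, then $\operatorname{rk}x<\operatorname{rk}z$, and we take $c$ with $x+c=z$. Here $y\le c$, because either $\operatorname{rk}y<\operatorname{rk}c$, or the ranks are equal and $y$ is soft.

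For (O6), the cases where one of $x,y,z$ is zero, or where $x=y+z$, are immediate. Otherwise take $e$ and $f$ soft, of ranks $\min(\operatorname{rk}x,\operatorname{rk}y)$ and $\min(\operatorname{rk}x,\operatorname{rk}z)$. Then $\operatorname{rk}(e+f)\ge\operatorname{rk}x$, with equality only if $x$ is soft. So $x\le e+f$.

For (O7), if $x_1$ and $x_2$ are comparable, take the larger. Otherwise they are distinct elements of $V$ of the same rank $n<\operatorname{rk}w$. Take $x$ soft, of rank strictly between $n$ and $\min(2n,\operatorname{rk}w)$.

For (O8), either $w=\infty$, and we take $z_1=z_2=0$, or $w=0$, and we take $x'\ll z_1\ll x$ and $y'\ll z_2\ll y$.

Finally, let $a,b,u$ generate $(\mathbb Z/2)^3$. Put $r=bu$ and $w=abu$, and let $s$ be the soft element $1/2$. Then
$$s\ll a,\qquad s\ll b,\qquad u\ll s+w,\qquad u+r=b+b,\qquad a+b=u+w,$$
and the last two sums are compact. Write $\to$ for performing a descent and $\Rightarrow$ for undoing one. We have the run
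$$\{a,w,r\}\to\{s,w,r\}\to\{u,r\}\to\{b,b\}\to\{s,b\}\Rightarrow\{a,b\}\to\{u,w\}\Rightarrow\{s,w,w\}\Rightarrow\{b,w,w\}.$$
The three undoings reverse the first, second and fourth steps, in that order. The first list has sum $\bar w+w=3_+$, and the last has sum $\bar w+b=3_-$. Since $3_-\not\le3_+$, axiom (R) fails. By the equivalence in Theorem 1, $S$ embeds in no Cuntz semigroup.

**References**

1. R. Antoine, F. Perera, L. Robert, and H. Thiel, *Edwards' condition for quasitraces on C\*-algebras*, Proc. Roy. Soc. Edinburgh Sect. A **151** (2021), 525–547.
2. R. Antoine, F. Perera, and H. Thiel, *Tensor products and regularity properties of Cuntz semigroups*, Mem. Amer. Math. Soc. **251** (2018), no. 1199.
3. P. Ara, J. Bosa, L. Cantier, E. Pardo, and E. Vilalta, *Super adaptable graphs and the realization problem*, arXiv:2609.21420.
4. P. Ara and K. R. Goodearl, *C\*-algebras of separated graphs*, J. Funct. Anal. **261** (2011), 2540–2568.
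5. P. Ara, K. R. Goodearl, K. C. O'Meara, and E. Pardo, *Separative cancellation for projective modules over exchange rings*, Israel J. Math. **105** (1998), 105–137.
6. G. M. Bergman, *Coproducts and some universal ring constructions*, Trans. Amer. Math. Soc. **200** (1974), 33–88.
7. B. Blackadar, *K-Theory for Operator Algebras*, second edition, Cambridge University Press, 1998.
8. K. T. Coward, G. A. Elliott, and C. Ivanescu, *The Cuntz semigroup as an invariant for C\*-algebras*, J. Reine Angew. Math. **623** (2008), 161–193.
9. E. Gardella and F. Perera, *The modern theory of Cuntz semigroups of C\*-algebras*, arXiv:2212.02290.
10. J. W. Helton and S. A. McCullough, *A Positivstellensatz for non-commutative polynomials*, Trans. Amer. Math. Soc. **356** (2004), 3721–3737.
11. R. H. Herman and L. N. Vaserstein, *The stable range of C\*-algebras*, Invent. Math. **77** (1984), 553–555.
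12. A. G. Ravnanger, M. Rørdam, and R. Toyota, *Proper infiniteness does not imply $K_1$-injectivity*, arXiv:2612.11305.
13. L. Robert, *The cone of functionals on the Cuntz semigroup*, Math. Scand. **113** (2013), 161–186.
14. M. Rørdam, *A simple C\*-algebra with a finite and an infinite projection*, Acta Math. **191** (2003), 109–142.
15. M. Rørdam and W. Winter, *The Jiang–Su algebra revisited*, J. Reine Angew. Math. **642** (2010), 129–155.
16. H. Thiel and E. Vilalta, *Nowhere scattered C\*-algebras*, J. Noncommut. Geom. **18** (2024), 231–263.
17. A. S. Toms, *On the classification problem for nuclear C\*-algebras*, Ann. of Math. **167** (2008), 1029–1044.
18. J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. **12** (1999), 1091–1102.
19. D. Voiculescu, *A non-commutative Weyl–von Neumann theorem*, Rev. Roumaine Math. Pures Appl. **21** (1976), 97–113.
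20. F. Wehrung, *Embedding simple commutative monoids into simple refinement monoids*, Semigroup Forum **56** (1998), 104–129.
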